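\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}

\title[Integrable data and soliton-free packets]{Global well-posedness of the 2D water wave equation for integrable data and for soliton-free wave packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known global existence theorems for two-dimensional deep gravity water waves require a weighted norm of the data to be small. We prove two that do not. First, data that are small in the unweighted space $W^{s,1}$ give global solutions, with uniformly bounded top-order energy, $t^{-1/2}$ decay and modified scattering. Second, a wave packet $\ep A_0(\ep x)e^{ix}/\sqrt2$ with a Schwartz envelope of any size gives a global solution with the same decay, provided that $A_0$ contains no soliton of the focusing cubic Schr\"odinger equation and $\ep$ is small. The decay estimate fails for soliton envelopes, and for small data in $W^{s,p}$ with any $p>1$. The proof replaces the scaling vector field by an atomic decomposition and an interaction functional of Glimm's type.
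\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
Consider an irrotational ideal fluid of infinite depth under unit gravity, without surface tension. Its surface $y=h(t,x)$, $x\in\mathbb R$, and the trace $\phi$ of its velocity potential satisfy
\begin{equation}\label{ww}
h_t=G(h)\phi,\qquad \phi_t=-h-\frac{\phi_x^2}2+\frac{(G(h)\phi+h_x\phi_x)^2}{2(1+h_x^2)},
\end{equation}
where $G(h)$ is the Dirichlet--Neumann operator. With $\Lambda=|D|^{1/2}$ and $u=h+i\Lambda\phi$, the linearized equation is $u_t+i\Lambda u=0$. Its solutions decay like $t^{-1/2}$ when the data are smooth and integrable.

The local theory is well understood \cite{Wu97,ABZ}. For small localized data, Wu \cite{Wu09} proved almost global existence. Global existence is due to Ionescu and Pusateri \cite{IP} and to Alazard and Delort \cite{AD}; see also Ifrim and Tataru \cite{IT}. Ai, Ifrim and Tataru \cite{AIT} reached nearly optimal regularity. Su and Wang \cite{SW} bounded the top-order energy uniformly in time under weak low-frequency assumptions. All these theorems use the scaling vector field and assume that a norm of $x\partial_xu_0$ is small.

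Without weights, data of size $\ep$ in a Sobolev space give solutions for a time $\ep^{-6}$, by Deng, Ionescu and Pusateri \cite{DIP1}; see also \cite{Wu20}. In three dimensions Ifrim, Pineau and Tataru \cite{IPT} have recently obtained global solutions with no localization. In two dimensions there is an obstruction. Wave packets follow the \emph{focusing} cubic Schr\"odinger equation
\begin{equation}\label{nls}
iA_s+A_{xx}+2|A|^2A=0,
\end{equation}
as Totz and Wu \cite{TW} proved on its natural time scale, and \eqref{nls} has solitons of arbitrarily small Sobolev norm. For this reason the conjecture of \cite{IT2} for general small data predicts only a long lifespan.

So the question is whether the solution disperses for all time when solitons are absent. We show that it does in two basic cases: when they are excluded by smallness in $L^1$, the critical Lebesgue space for \eqref{nls}, and when they are excluded by the spectrum of the envelope.

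\subsection{Main theorems}
Let $P_\la$, $\la\in2^{\mathbb Z}$, be the Littlewood--Paley projections, let $w(\la)=\la^{1/3}\jp\la^{100}$, and set
\[
\|f\|_X=\sum_\la w(\la)\|P_\la f\|_{L^1},\qquad \|f\|_{\cC^r}=\sum_\la\jp\la^r\|P_\la f\|_{L^\infty}.
\]
With $B=(G(h)\phi+h_x\phi_x)/(1+h_x^2)$ and $T_B$ the paraproduct, the top-order energy is
\[
\cE_N=\|h\|_{H^N}+\|\Lambda(\phi-T_Bh)\|_{H^N}+\|\Lambda\phi\|_{H^{N-1/2}}.
\]
Throughout, $N$ is a fixed, sufficiently large integer.

\begin{thm}[Integrable data]\label{thm1}
There is $\ep_0>0$ such that if $\|u_0\|_{H^{N+1}}+\|u_0\|_X\le\ep\le\ep_0$, then the following hold.
\begin{enumerate}
\item The solution of \eqref{ww} is global, and
\[
\cE_N(t)\le C\ep,\qquad \|u(t)\|_{\cC^{99}}\le C\ep\jp t^{-1/2}.
\]
\item There are $F_\infty\in L^2$ and a real phase $\Phi$ such that $e^{it|\xi|^{1/2}-i\Phi(t,\xi)}\hat u(t,\xi)\to F_\infty$ in $L^2$ as $t\to\infty$. For each $\xi\ne0$,
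\[
\Phi(t,\xi)=\big(-\pi^{-1}|\xi|^4|F_\infty(\xi)|^2+o(1)\big)\log t.
\]
\end{enumerate}
In particular this holds when $(h_0,\phi_0)$ is small in $W^{N+3,1}$.
\end{thm}

Call a Schwartz function $A_0$ \emph{soliton-free} if the inverse transmission coefficient of the Zakharov--Shabat system $\psi_x=\left(\begin{smallmatrix}-iz&A_0\\-\bar A_0&iz\end{smallmatrix}\right)\psi$ has no zero in $\operatorname{Im}z\ge0$. Consider data
\begin{equation}\label{packet}
u_0=\tfrac{\ep}{\sqrt2}A_0(\ep x)e^{ix}+r,\qquad \|r\|_{H^{N+1}}+\|r\|_X\le\ep^{1/2}.
\end{equation}

\begin{thm}[Large wave packets]\label{thm2}
Let $A_0$ be soliton-free. There are $\ep_0,C>0$, depending on $A_0$, such that for $0<\ep\le\ep_0$ the solution with data \eqref{packet} exists for all $t\ge0$, and
\[
\cE_N(t)\le C\ep^{1/2},\qquad \|u(t)\|_{\cC^{99}}\le C\jp t^{-1/2}.
\]
\end{thm}

\begin{prop}[Sharpness]\label{sharp}
For $A_0=\operatorname{sech}$ and $r=0$, we have $\sup_t t^{1/2}\|u(t)\|_{L^\infty}\to\infty$ as $\ep\to0$.
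\end{prop}

\begin{rem}\leavevmode
\begin{itemize}
\item The hypothesis of Theorem \ref{thm1} is translation invariant and imposes no rate of decay at infinity. It allows infinitely many packets at arbitrary distances.
\item The data in Proposition \ref{sharp} are bounded in $W^{s,1}$ and tend to zero in $W^{s,p}$ for every $p>1$. So the decay estimate in Theorem \ref{thm1} needs both the exponent $p=1$ and the smallness.
\item Theorem \ref{thm2} is not perturbative, since the cubic term has order one on the time scale $\ep^{-2}$. It covers all Schwartz envelopes with $\|A_0\|_{L^1}<\pi/2$ \cite{KS}, and also envelopes with arbitrarily large reflection coefficient.
\item We assume finite energy and many derivatives, so our hypotheses do not contain those of \cite{AIT,SW}. We prove nothing about the global fate of solitons.
\end{itemize}
\end{rem}

\subsection{The difficulty and the main idea}
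Take $u_0=\sum\ep_n\psi(x-y_n)$ with $\sum|\ep_n|\le\ep$. At time $t$, packets with $|y_n-y_{n'}|\lesssim t$ overlap and have unrelated frequencies, so the four- and five-wave resonances all occur. Packets with $|y_n-y_{n'}|\sim\sqrt t$ interact at critical strength, with no gain in $t$. This can happen on infinitely many dyadic time intervals, and we cannot afford to lose a factor $1+C\ep^2$ on each.

We write the Fourier profile $F$ of the solution as an $\ell^1$ sum of \emph{atoms} $g_n(\xi)e^{-iy_n\xi}$, with $g_n$ smooth on the scale $t^{-1/2}$. In the associated norm the equation reduces to
\[
\partial_tF=i\cW F+\cT_t(F,F,F)+O(t^{-1-\beta}),
\]
where $\cW$ has a real, slowly varying symbol and $\cT_t$ is a cubic term of Schr\"odinger type. On each dyadic interval we rotate every atom by a real phase and turn the error into new atoms. The error is bounded by a sum over pairs of atoms, and \emph{each pair contributes essentially once}, when $\sqrt t$ passes its separation. This is analogous to Glimm's interaction estimate for conservation laws \cite{Gl}. For a large packet, each small atom also passes once through the Benjamin--Feir unstable band of the large one. We solve that passage explicitly.

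Several ingredients come from earlier work. The energy inequality is from \cite{DIP1}, and \cite{DIP2} combines it with a frequency truncation and a similar normal form. The quadratic normal form is the known one; compare \cite{CS2,AD}. The cancellation in Lemma \ref{cubic} is due to Dyachenko and Zakharov \cite{DZ}. Phase corrections and the stationary phase analysis of $\cT_t$ follow \cite{HN,KP}. The scale $\sqrt t$ is that of the wave packets in \cite{IT}, and our norm is a rescaled Sj\"ostrand norm \cite{Sj}. The estimate \eqref{local} plays the part of the localization lemmas of \cite{SW}.

\subsection{Outline of the paper}
Section 2 collects the tools. Section 3 deduces the theorems from a main proposition. Section 4 derives the reduced equation, and Section 5 solves it on one dyadic interval. Sections 6 and 7 sum over the intervals, for small data and for large packets respectively.

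\subsection{Notation and convention}
We write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\omega(\xi)=|\xi|^{1/2}$ and $H=-i\operatorname{sgn}D$. The even cutoff $\chi$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. We put $\chi_r=\chi(\cdot/r)$, and $\varphi_\la=\chi_\la-\chi_{\la/2}$ is the symbol of $P_\la$. We fix absolute constants
\[
N^{-1}\ll\gamma\ll\beta\ll\alpha\ll\delta\ll1.
\]
For a dyadic time $T$ we put $L=T^\alpha$, and $\lessapprox$ means $\lesssim$ up to a factor $T^{C\gamma}$. Constants $C$ in exponents are absolute. The \emph{Wiener norm} of a symbol is the total mass of its inverse Fourier transform. A multilinear operator is a superposition of products of translates of its inputs, with total mass equal to this norm.

\section{Preliminaries}

\subsection{The energy inequality}
For small solutions $\|u\|_{H^{N-1}}\lesssim\cE_N\lesssim\|u\|_{H^{N+1}}$. By the local theory \cite{ABZ,AD}, the solution is unique and continues as long as $\cE_N$ stays small. Theorem 1.1 of \cite{DIP1}, in the case of the line and with $N_1=4$ there, gives for such solutions
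\begin{equation}\label{energy}
\cE_N(t)^2\lesssim\cE_N(0)^2+\sup_{[0,t]}\cE_N^2\int_0^t\|u(t')\|_{\cC^5}^3\,dt'.
\end{equation}

\subsection{Cubic structure}
A \emph{monomial} is obtained from $u,\bar u,Hu,H\bar u$ by taking products and applying $\Lambda$ or $H\Lambda$. An \emph{admissible polynomial} is a linear combination of monomials whose last operation is $\Lambda$ or $H\Lambda$. Define
\[
v=u+\tfrac12|D|(Hh)^2+i\Lambda H(Hh\cdot|D|\phi),\qquad F(t,\xi)=e^{it\omega(\xi)}\hat v(t,\xi).
\]
The next lemma is proved in Appendix A.

\begin{lemma}\label{expand}
If $\cE_N\ll1$, then $(\partial_t+i\Lambda)v=M_3(v)+M_4(v)+M_5(v)+\mathcal R$. Here $M_n$ is an admissible polynomial of degree $n$, with symbol homogeneous of degree $n-\frac12$, and
\begin{gather}
\|P_\la\mathcal R\|_{L^1}\lesssim\la^{1/2}\cE_N^2\|u\|_{\cC^{99}}^4,\label{rem}\\
\|P_\la(\partial_t+i\Lambda)v\|_{L^1}+\|P_\la(v-u)\|_{L^1}\lesssim\la^{1/2}\jp\la^{-N/2}\cE_N^2.\label{crude}
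\end{gather}
\end{lemma}

Let the inputs of $M_n$ have frequencies $k_j$. Put $\tau_j=\omega(k_j)$ for an input $v$ and $\tau_j=-\omega(k_j)$ for an input $\bar v$. Let
\[
k=\sum k_j,\qquad \tau=\omega(k),\qquad \Omega=\sum\tau_j-\tau.
\]
A \emph{piece} of $M_n$ is obtained by fixing the conjugations and the signs of $k_j,k$, and inserting $\varphi_\la(k)\prod\varphi_{\la_j}(k_j)$. It contributes to $\partial_tF$ a multilinear term $\cN_t(F,\dots,F)$, which depends explicitly on $t$ only through $e^{-it\Omega}$. The kernels of $\Lambda\chi(D)$ and $H\Lambda\chi(D)$ are $O(\jp x^{-3/2})$. Hence the kernel $\mathsf k$ of a piece satisfies
\begin{equation}\label{kernel}
\int|\mathsf k|\lesssim\la^{1/2}\max_j\la_j^{n-1},\qquad\text{and}\qquad \int|\mathsf k(z)||z|^{1/4}dz\lesssim L^C\quad\text{if }\la,\la_j\in[L^{-1},L].
\end{equation}
A cubic piece is \emph{even} if exactly two of $k_1,k_2,k_3,-k$ are positive, and \emph{odd} otherwise. Let $\la_*$ be the second smallest of $\la_1,\la_2,\la_3,\la$. For a term $v\bar vv$ we write the arguments of the three profiles as $\xi_1,\xi_2,\xi_3$, and the output frequency as $\xi=\xi_1-\xi_2+\xi_3$.

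\begin{lemma}\label{cubic}
\begin{enumerate}
\item The symbol of $M_3$ is purely imaginary. The coefficient of $e^{i\xi x}$ in $M_3(e^{i\xi x})$ is $-\frac i2|\xi|^{5/2}$.
\item On an odd piece the symbol is $\Omega\tau^3$ times a linear form in $\tau_1,\tau_2,\tau_3,\tau$.
\item Suppose that $|\Omega|\le\theta\la_*^{1/2}$, $\theta\ll1$, at a point of an even piece. Then the piece has type $v\bar vv$ and, up to exchanging $\xi_1$ and $\xi_3$, both $\xi_1/\xi_2$ and $\xi_3/\xi$ are $1+O(\theta^{1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first terms in the expansion of $G(h)$ are \cite{CS1}
\[
G_1=DhD-|D|h|D|,\qquad G_2=-\tfrac12\big(D^2h^2|D|+|D|h^2D^2-2|D|h|D|h|D|\big).
\]
With $\mathcal Q=\frac12((|D|\phi)^2-\phi_x^2)$, the cubic term is $J_1+i\Lambda J_2$, where
\begin{align*}
J_1&=G_2\phi+|D|(Hh\cdot HG_1\phi),\\
J_2&=|D|\phi\cdot\big(h|D|^2\phi-|D|(h|D|\phi)\big)+H(HG_1\phi\cdot|D|\phi)+H(Hh\cdot|D|\mathcal Q).
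\end{align*}
Up to a real factor, the symbol is the trilinear coefficient for $h=\sum e^{ik_jx}$, $\phi=\sum e^{ik_jx}/(i\tau_j)$. This coefficient is imaginary for $J_1$ and real for $J_2$. For $h=\cos x$, $\phi=\sin x$, the first harmonics of $J_1$ and $J_2$ are $\frac14\sin x$ and $-\frac34\cos x$. This proves (1).

By reflection let $k>0$. If all $k_j>0$, then $G_1=G_2=0$ and
\[
J_2=2\tau_1\tau_2\tau_3\sum\tau_j+2\sum_{i<j}\tau_i\tau_j(\tau_i^2+\tau_j^2)=2k\sum_{i<j}\tau_i\tau_j=k\Omega(\Omega+2\tau).
\]
If $k_1>0>k_2,k_3$, put $s=\tau_2+\tau_3$, $p=\tau_2\tau_3$, $q=\tau_2^2+\tau_3^2$. The two terms of $J_1$ give $-2ikps$ and $2ik^2s+2ikps$. The three terms of $J_2$ give $2kp$, $-2p(2k+q)$ and $2pq$. Since $\tau_1^2=\tau^2+q$, the total is
\[
2i\tau^3(\tau s-p)=i\tau^3\Omega(\tau_1+\tau-s).
\]
This proves (2).

For (3), let $k_1,k_3>0>k_2$ and now put $(p,q,r,s)=(\tau_1,\tau_3,-\tau_2,\tau)$. Then $p^2+q^2=r^2+s^2$ and $\Omega=p+q-r-s$. The claim is that $\{p,q\}=\{r,s\}$ up to relative errors $O(\theta^{1/2})$. By symmetry assume that $|s|$ is largest and $|p|\le|q|$. Then $|r|\le|p|\sim\la_*^{1/2}$ and $|q|\sim|s|$. We have
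\[
2(p-r)(q-r)=\Omega(\Omega+2s)=O(\theta|pq|).
\]
So $|p-r|\lesssim\theta^{1/2}|p|$ or $|q-r|\lesssim\theta^{1/2}|q|$, and the bound on $\Omega$ matches the other pair.
\end{proof}

\subsection{Atoms}
For dyadic $T\ge1$ put $R=R_\la=\max(T^{1/2}\la^{-3/4},\la^{-1})$. Let $\psi_l=\psi(\cdot-l)$, $l\in\mathbb Z$, be a smooth partition of unity with $\psi$ compactly supported. For $F=\hat f$ define
\[
\|F\|_{Z}=\|F\|_{Z_T}=\sum_\la w(\la)\sum_l\big\|\mathcal F\big(\psi_l(\cdot/R_\la)P_\la f\big)\big\|_{L^\infty}\lesssim\|f\|_X.
\]
For a function on $I_\la=\pm[\la/4,4\la]$ let $|g|_\la=\sum_{j=0}^{20}R_\la^{-j}\|\partial^jg\|_{L^\infty}$. Let $|g|_\la'$ be the same sum without $j=0$. An \emph{atom} with center $y$ is a function $g(\xi)e^{-iy\xi}$ with $g$ supported in some $I_\la$. Its \emph{size} is $e=w(\la)|g|_\la$ and its \emph{variation} is $e'=w(\la)|g|'_\la$. On $|\xi|\sim\la$ we write $g=O_2(r)$ if $|\partial^jg|\lesssim rR_\la^j$ for $j\le2$.

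\begin{lemma}\label{atoms}
\begin{enumerate}
\item Every $F\in Z$ is a sum of atoms of total size $\lesssim\|F\|_Z$.
\item If $g$ is supported in $|\xi|\sim\la$ and $|\partial^jg|\le(\rho R)^j$ for $j\le2$, with $\rho\ge1$, then $\|ge^{-iy\xi}\|_Z\lesssim\rho w(\la)$.
\item Let $\hat v=e^{-it\omega}ge^{-iy\xi}$, with $g$ supported in $I_\la$, $|g|_\la\le1$ and $t\sim T$. Then
\begin{equation}\label{disp}
|v(x)|\lesssim R^{-1}\big(1+|x-y|/(\la R^2)\big)^{-2}.
\end{equation}
If $\la\ge T^{-2}$ and $\xi(x)$ minimizes $|x-y-t\omega'(\xi)|$ on $I_\la$, then
\begin{equation}\label{local}
|v(x-z)-e^{-iz\xi(x)}v(x)|\lesssim R^{-1}\min(1,|z|/R).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply each $\mathcal F(\psi_l(\cdot/R)P_\la f)$ by a cutoff equal to $1$ on the support of $\varphi_\la$, and use Bernstein's inequality in $\xi$. For (2), two integrations by parts bound the $l$-th term of the norm by $\min(1,\rho^2|l-y/R|^{-2})$.

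In (3) the case $R=\la^{-1}$ is immediate. Otherwise the derivative of the phase is $\gtrsim R^2|\xi-\xi(x)|$ in absolute value. Decompose dyadically in $R|\xi-\xi(x)|$ and integrate by parts. This gives $|v|\lesssim R^{-1}$. With the extra factor $e^{-iz\xi}-e^{-iz\xi(x)}$ it gives \eqref{local}. For $|x-y|\gg\la R^2$, two integrations by parts give $\la R^2|x-y|^{-2}$, which implies \eqref{disp}.
\end{proof}

By (1) and (2), smooth dyadic cutoffs and multiplication by $e^{-iy\xi}$ are uniformly bounded on $Z$. Also $\|F\|_{Z_{T'}}\lesssim\|F\|_{Z_T}$ for $T'\ge T$.

\section{Main proposition and the proof of the main theorems}

\subsection{Bootstrap assumptions}
At time $t$ we use $Z=Z_T$, where $T$ is the largest power of two with $T\le\max(t,1)$. Assume on $[0,T^*]$ that
\begin{equation}\label{boot}
\cE_N(t)\le\ep_1,\qquad\|F(t)\|_Z\le\mu,\qquad\text{where }\ep_1\le\mu,\quad\ep_1(1+\mu^2)\ll1.
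\end{equation}

\begin{lemma}\label{conseq}
Under \eqref{boot}, $F$ is continuous in each $Z_T$. With constants independent of $\mu$,
\[
\|u(t)\|_{\cC^{99}}\lesssim\mu\jp t^{-1/2},\qquad\cE_N(t)\lesssim\cE_N(0),\qquad\|F(t)-\hat u_0\|_Z\lesssim\ep_1^2\jp t^{3/2}.
\]
\end{lemma}

\begin{proof}
The first bound holds for $v$ by \eqref{disp}. It passes to $u$ because $\|v-u\|_{\cC^{99}}\lesssim\|u\|_{\cC^{102}}^2\lesssim\ep_1\|u\|_{\cC^{99}}$. The second follows from \eqref{energy}, since $\int_0^\infty\min(\ep_1,\mu t^{-1/2})^3dt\lesssim\ep_1\mu^2$. The third and the continuity follow from \eqref{crude} and
\begin{equation}\label{L1}
\|e^{it\Lambda}P_\la\|_{L^1\to L^1}\lesssim\jp{t\la^{1/2}}^{1/2}.\qedhere
\end{equation}
\end{proof}

\subsection{Main proposition}
\begin{prop}\label{main}
Assume \eqref{boot}.
\begin{enumerate}
\item For the data of Theorem \ref{thm1} and $\ep_1=\mu=\ep^{2/3}$, we have $\|F(t)\|_Z\lesssim\ep$ on $[0,T^*]$.
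\item For the data of Theorem \ref{thm2} and $\ep_1=\ep^{1/3}$, we have $\|F(t)\|_Z\le\mu_0$ on $[0,T^*]$ if $\ep\le\ep_0(A_0,\mu)$. Here $\mu_0$ depends only on $A_0$.
\end{enumerate}
\end{prop}

\subsection{Proof of the main theorems}
In case (2), choose $\mu$ to be a large multiple of $\mu_0$. In both cases, Proposition \ref{main} and Lemma \ref{conseq} improve \eqref{boot} by a large factor. Since the norms $Z_T$ and $Z_{2T}$ are equivalent, a continuity argument gives \eqref{boot} for all $t\ge0$. Lemma \ref{conseq}, applied with the improved bounds, gives Theorem \ref{thm2} and Theorem \ref{thm1}(1); negative times in the latter follow by reversibility. Theorem \ref{thm1}(2) is proved in Section 6, and Proposition \ref{sharp} in Section 7.

\section{Estimates for the nonlinear terms}
From now on we assume \eqref{boot}, and implicit constants may depend on an upper bound for $\mu$. In Sections 4 and 5 we work on $[T,2T]\cap[0,T^*]$, where $T\ge T_0$ and $T_0$ is large in terms of that bound.

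\subsection{A bound that ignores oscillation}
Put $\|F\|_{Z^\sharp}=\|F\|_Z+T^{1/2}\|F\|_{L^2}$. Let $\|f\|_{p,q}$ be the $\ell^p$ norm of the sequence $\|f\|_{L^q([jT,(j+1)T])}$.

\begin{lemma}\label{rough}
Let $t\sim T$ and $\la,\la_j\le T^\gamma$. Then
\begin{equation}\label{out}
\|e^{it\omega}\varphi_\la\hat f\|_{Z^\sharp}\lessapprox T^{1/2}\|f\|_{1,2}.
\end{equation}
For a piece of $M_n$, and any ordering of its inputs,
\begin{equation}\label{gen}
\|\cN_t(F_1,\dots,F_n)\|_{Z^\sharp}\lessapprox T^{1-n/2}\la^{1/2}\|F_1\|_{L^2(|\xi|\sim\la_1)}\,\la_2^{1/6}\|F_2\|_Z\prod_{j\ge3}\la_j^{5/12}\|F_j\|_Z.
\end{equation}
Moreover $\|F_1\|_{L^2(|\xi|\sim\la_1)}\lesssim\la_1^{1/6}\|F_1\|_Z$.
\end{lemma}

\begin{proof}
Let $f$ be supported in an interval of length $T$. We claim that
\[
\|e^{it\Lambda}P_\la f\|_{L^1}\lesssim(1+\la^{-1/4})T^{1/2}\|f\|_{L^2}.
\]
For $\la\le T^{-2}$ use \eqref{L1}. Otherwise use Cauchy--Schwarz within distance $CT(1+\la^{-1/2})$ of the interval. Beyond that distance the kernel has $L^1$ norm $O(1)$. Summing over the intervals gives \eqref{out}.

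By \eqref{disp}, an atom of size one gives $\|v\|_{L^\infty}\lesssim T^{-1/2}\la^{5/12}$ and $\|v\|_{2,\infty}\lesssim T^{-1/2}\la^{1/6}$. Now use \eqref{kernel} and $\|v_1\cdots v_n\|_{1,2}\le\|v_1\|_{L^2}\|v_2\|_{2,\infty}\prod_{j\ge3}\|v_j\|_{L^\infty}$.
\end{proof}

Call a term in $\partial_tF$ \emph{negligible} if its integral over $[T,t]$ is $O_{Z^\sharp}(\mu^2T^{-3\beta})$. By \eqref{rem}, \eqref{crude} and \eqref{L1}, outputs with $\la>T^\gamma$ and the remaining part of $\mathcal R$ are negligible. So are terms with an input frequency above $T^\gamma$, since the energy bound makes them $O(\mu^2\la^{1/2}T^{-10})$ in $L^1$. By \eqref{gen}, $M_5$ and all pieces with a frequency below $T^{-6}$ are negligible. This leaves $O(\log^5T)$ pieces of $M_3$ and $M_4$. The same bounds give
\begin{equation}\label{dt}
\|\varphi_\la\partial_tF\|_{L^2}\lessapprox\mu^2\la^{1/2}T^{-1}\qquad(\la\lesssim T^\gamma).
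\end{equation}

\subsection{Averaging in time}
Let $\nu\ge T^{-1+\beta}$, and let $\cN_t^\nu$ be $\cN_t$ with the symbol multiplied by $\chi_\nu(\Omega)$. By Fourier inversion in $\Omega$, there are bounded, rapidly decreasing $\varrho_1,\varrho_2$ such that
\[
\cN_t^\nu=\int\nu\varrho_1(\nu s)\cN_{t+s}\,ds,\qquad\cN_t-\cN_t^\nu=\partial_t\mathcal M_t,\qquad\mathcal M_t=\int\varrho_2(\nu s)\cN_{t+s}\,ds.
\]
The range $|s|\ge t/2$ contributes $O(T^{-100})$, because a piece maps $(L^2)^n$ to $Z^\sharp$ with norm $\lesssim(T+|s|)^C$. So $\cN^\nu_t$ and $\nu\mathcal M_t$ inherit every bound that $\cN_t$ satisfies for $t\sim T$. We shall use
\begin{equation}\label{avg}
\int_T^t(\cN_{t'}-\cN_{t'}^\nu)(F)\,dt'=\big[\mathcal M_{t'}(F)\big]_T^t-\sum\int_T^t\mathcal M_{t'}(F,\dots,\partial_{t'}F,\dots,F)\,dt'.
\end{equation}

\subsection{The quartic terms}
\begin{lemma}
$M_4$ is negligible.
\end{lemma}

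\begin{proof}
By \eqref{gen} we may assume that all five frequencies lie in $[L^{-1},L]$. Take $\nu=T^{-\delta}$. By \eqref{gen}, \eqref{dt} and \eqref{avg}, $\cN_t-\cN_t^\nu$ is negligible.

Apply $\cN_t^\nu$ to four atoms of size one, with centers $y_j$. Its kernel satisfies $\int|\mathsf k|\jp z^{1/4}\le T^{C\delta}$. Use \eqref{local} on each factor and \eqref{disp} on the others. In physical space, the term equals the product of the four waves times the symbol at the points $\xi_j(x)$, up to an error $T^{-3/2-1/8+C\delta}$ in $\|\cdot\|_{1,2}$. Let $S$ be the set of $x$ where this value of the symbol is nonzero. It lies in an interval of length $TL^C$. By \eqref{out} it suffices to show that
\begin{equation}\label{sub}
|S|\le T\nu^{1/6}L^C,
\end{equation}
for then the $Z^\sharp$ norm is at most $T^{-1-\delta/12}L^C$.

On $S$ we have $\omega'(\xi_j(x))=(x-y_j)/t$. Put $z=2(x-y_1)/t$, $z_j=2(y_j-y_1)/t$ and $s_j=\operatorname{sgn}k_j$. Then $\tau_j=s_j/(z-z_j)$ and $k_j=s_j\tau_j^2$. Let $p(z)=\operatorname{sgn}k\sum s_j/(z-z_j)$, so that $p'=-|k|$ and $p^2+p'=\Omega(\Omega+2\tau)$. On $S$,
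\[
|z|,|z_j|\le L,\qquad|z-z_j|\ge L^{-1},\qquad|p'|\gtrsim L^{-1},\qquad|p^2+p'|\le\nu L^C.
\]
The polynomial $P=(p^2+p')\prod(z-z_j)^2$ has degree at most six. Let $\|P\|$ be the largest modulus of its coefficients. By Remez's inequality, \eqref{sub} follows if $\|P\|\ge L^{-C}$ whenever $S\neq\emptyset$.

Expand $p=\sum_{l\ge0}a_lz^{-l-1}$ at infinity. The coefficient of $z^6$ in $P$ is $a_0^2-a_0$, and $a_0$ is an even integer. So we are done if $a_0\ne0$. If $a_0=0$, then
\[
p^2+p'=-2a_1z^{-3}+(a_1^2-3a_2)z^{-4}+(2a_1a_2-4a_3)z^{-5}+\cdots.
\]
Hence $|a_1|+|a_2|+|a_3|\le L^C\|P\|$. These numbers determine the numerator of $p$ linearly, so $|p'|\le L^C\|P\|$ on $S$. Therefore $\|P\|\ge L^{-C}$.
\end{proof}

\subsection{The cubic terms}
On an odd piece, Lemma \ref{cubic}(2) lets us divide the symbol by $\Omega$, and the quotient still obeys \eqref{gen}. Integrating by parts in time and using \eqref{dt}, we see that odd pieces are negligible.

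For an even piece, \eqref{gen} gains a factor $\la_*^{1/2}$, whichever input is placed in $L^2$. Indeed, either $\la\le\la_*$, or two inputs have frequency at most $\la_*$ and can be made to contribute $\la_*^{1/6+5/12}$. So pieces with $\la_*\le T^{-1-8\beta}$ are negligible. For the others take
\[
\nu=T^{-1/2+8\beta}\la_*^{1/2}.
\]
Then every term on the right of \eqref{avg} is $\lessapprox\mu^2T^{-8\beta}$ in $Z^\sharp$. Let $\cN^{\rm res}_t$ be the sum of the remaining operators $\cN_t^\nu$. We have shown that
\begin{equation}\label{first}
F=F^{(1)}+O_{Z^\sharp}(\mu^2T^{-3\beta}),\qquad F^{(1)}(t):=F(T)+\int_T^t\cN^{\rm res}_{t'}(F)\,dt'.
\end{equation}

To estimate $\cN^{\rm res}$ without the loss $T^{1/2}$ in \eqref{gen}, we first treat a slowly varying potential. For a symbol $V(x,\xi)$ and $\hat v=e^{-it\omega}F$ put
\[
\operatorname{Op}(V)F(\xi)=e^{it\omega(\xi)}\int e^{-ix\xi}V(x,\xi)v(x)\,dx.
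\]

\begin{lemma}\label{pot}
Let $F=ge^{-iy\xi}$ be an atom of size one and $t\sim T$. Suppose that $V$ has $x$-spectrum in $[-d,d]$, with $d\le\la/100$, and that $V=O_2(1)$ in $\xi$, uniformly in $x$. Then $\|\operatorname{Op}(V)F\|_Z\lesssim\jp{dR}^C$. If $dR\le1$, then
\[
\operatorname{Op}(V)F=V(y+t\omega'(\xi),\xi)F+O_Z(dR).
\]
\end{lemma}

\begin{proof}
We have
\[
e^{iy\xi}\operatorname{Op}(V)F=\frac1{2\pi}\iint V(y+t\omega'(\xi)+z,\xi)\,e^{iz\eta}\chi_d(\eta)\,\Xi(\xi,\eta)\,d\eta\,dz,
\]
with $\Xi=e^{-it(\omega(\xi+\eta)-\omega(\xi)-\eta\omega'(\xi))}g(\xi+\eta)$. For $j,l\le2$, the derivatives $(R^{-1}\partial_\xi)^j(d\partial_\eta)^l\Xi$ are $O(\jp{dR}^C)$. When $dR\le1$, the same derivatives of $\Xi-g(\xi)$ are $O(dR)$. A derivative $R^{-1}\partial_\xi$ on the first argument of $V$ costs $dR$. Replacing $\Xi$ by $g(\xi)$ gives the stated main term. Apply Lemma \ref{atoms}(2).
\end{proof}

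By Lemma \ref{cubic}(3), $\cN^{\rm res}$ has type $v\bar vv$. We use the variables
\[
\xi_1=\xi+\sigma,\qquad\xi_2=\xi+\eta+\sigma,\qquad\xi_3=\xi+\eta.
\]

\begin{lemma}\label{res}
In a piece of $\cN_t^{\rm res}$, replace the symbol by $n\chi_\nu(\Omega)$, where $n$ has the same dyadic localization and Wiener norm at most one. For $t\sim T$, the resulting operator $Z^3\to Z$ has norm $\lesssim T^{-1+C\beta}\la_2^{5/6}$. If all frequencies lie in $[L^{-1},L]$, then $|\Omega|\ge L^{-C}|\eta\sigma|$ on its support.
\end{lemma}

\begin{proof}
Fix a small $c_0>0$. Split smoothly into the regions $|\sigma|\gtrsim c_0|\xi|$, $|\eta|\gtrsim c_0|\xi|$ and $|\eta|+|\sigma|\lesssim c_0|\xi|$. The first two are symmetric. In each region $n$ can be removed by translating the inputs.

In the first region, Lemma \ref{cubic}(3) and the mean value theorem give $|\Omega|\sim|\eta|\la_*^{-1/2}$. So we may insert $\chi_d(\eta)$ with $d=CT^{-1/2+8\beta}\la_*$. Then $dR_\la\lessapprox T^{8\beta}$. Remove $\chi_\nu(\Omega)$ by time averaging. Apply Lemma \ref{pot} with $V=\chi_d(D)(v_1\bar v_2)$, which is $O(T^{-1}\la_2^{5/6})$.

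In the last region $\Omega=\eta\sigma q(\xi,\eta,\sigma)$, with $q$ smooth, homogeneous and of size $\la^{-3/2}$. For three atoms the output is $e^{-i(y_1-y_2+y_3)\xi}$ times
\[
\iint e^{-it\Omega-i(y_1-y_2)\sigma-i(y_3-y_2)\eta}\chi_\nu(\Omega)\,\Xi(\xi,\eta,\sigma)\,d\eta\,d\sigma,
\]
where $\Xi$ is smooth on the scale $R^{-1}$. Remove $\chi_\nu$ by time averaging. The map $R^{-2}t\nabla_{\eta,\sigma}\Omega$ is bi-Lipschitz. Integration by parts, as for \eqref{disp}, bounds the integral by $R^{-2}\prod|g_j|_\la$, uniformly in the centers. Since $\partial_\xi\Omega=\Omega\,\partial_\xi q/q$, a derivative in $\xi$ produces integrals of the same form and a factor $R+T\nu/\la\lessapprox T^{8\beta}R$. Apply Lemma \ref{atoms}(2), and note that $R^{-2}w(\la)^{-2}\le T^{-1}\la^{5/6}$. The lower bound on $\Omega$ is clear in each region.
\end{proof}

\subsection{The structure of the water wave equation}
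Put
\[
a=T^{-1/2-\delta},\quad b=T^{-1/2+2\delta},\quad\vartheta=\sum_{L^{-1}\le\la\le T^\gamma}\varphi_\la,\quad\kappa=t|\omega''(\xi)|,\quad c(\xi)=-\frac{|\xi|^4\vartheta(\xi)^4}\pi,
\]
so that $\kappa\sim R_\la^2$ on the support of $c\varphi_\la$. Define
\[
\cT_t(F_1,F_2,F_3)=\frac{ic(\xi)}t\,\frac\kappa{2\pi}\iint e^{-i\kappa\eta\sigma}\chi_b(\eta)\chi_b(\sigma)F_1(\xi+\sigma)\bar F_2(\xi+\eta+\sigma)F_3(\xi+\eta)\,d\eta\,d\sigma.
\]

\begin{prop}[Key proposition]\label{key}
There is $\tilde F$ with $\tilde F(T)=F(T)$ and $\|\tilde F-F\|_Z\lesssim\mu^2T^{-\beta}$ such that
\begin{equation}\label{model}
\partial_t\tilde F=i\cW\tilde F+\cT_t(\tilde F,\tilde F,\tilde F)+O_Z(\mu^2T^{-1-\beta}).
\end{equation}
Here $\cW=\operatorname{Op}(W)$. The symbol $W$ is real, vanishes unless $L^{-1}\lesssim|\xi|\lesssim T^\gamma$, has $x$-spectrum in $[-2a,2a]$, and satisfies
\begin{equation}\label{Wb}
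|\partial_x^l\partial_\xi^jW|\lesssim\|\tilde F\|_Z^2\,T^{-1}\jp\xi^3a^lb^{-j}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{res}, $\|\partial_tF^{(1)}\|_Z\lesssim\mu^3T^{-1+C\beta}$. By \eqref{first}, $\|F-F^{(1)}\|_{L^2}\lesssim\mu^2T^{-1/2-3\beta}$. So \eqref{gen} gives
\[
\partial_tF^{(1)}=\cN_t^{\rm res}(F^{(1)})+O_Z(\mu^2T^{-1-\beta}).
\]
By \eqref{kernel} and Lemma \ref{res}, the pieces with a frequency below $L^{-1}$ contribute $\mu^3T^{-1+C\beta}L^{-1/2}$ and can be dropped.

Let $im$ be the symbol of the part $v\bar vv$ of $M_3$, taken symmetric in $\xi_1,\xi_3$ and multiplied by $\vartheta(\xi)\prod\vartheta(\xi_j)$. We include the Fourier constant $(2\pi)^{-2}$ in $m$. Then $m$ is real, and $m(\xi,\xi,\xi)=c\kappa/(2\pi t)$ by Lemma \ref{cubic}(1). Let
\[
\Upsilon=\chi_b(\eta)\chi_b(\sigma)+\chi_a(\eta)(1-\chi_b(\sigma))+\chi_a(\sigma)(1-\chi_b(\eta)).
\]
Where $\Upsilon\ne1$ we have $|\eta\sigma|\ge ab=T^{-1+\delta}$, and so $|\Omega|\gg T^{-1+\delta/2}$. Apply \eqref{avg} to this part, with $T^{-1+\delta/2}$ in place of $\nu$, and use Lemma \ref{res} and the bound on $\partial_tF^{(1)}$. Its time integral is $O_Z(\mu^3T^{-\delta/4})$. Subtract this integral from $F^{(1)}$ to obtain $\tilde F$. Where $\Upsilon\neq0$ the pieces are even and $\chi_\nu(\Omega)=1$. By Lemma \ref{res} again, $\tilde F$ solves the equation with symbol $im\Upsilon$, up to the stated error.

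In the first term of $\Upsilon$, replace $m$ by $m(\xi,\xi,\xi)$ and $t\Omega$ by $\kappa\eta\sigma$. This gives $\cT_t$. The other two terms contribute equally. Put $\zeta=(\xi_1+\xi_2)/2$, and let $m^\flat(\zeta,\xi)$ be $m(\zeta,\zeta,\xi)$ mollified in $\xi$ on the scale $b$. Replace $m$ by $m^\flat$ and $\sigma$ by $\zeta-\xi$. This gives $i\cW\tilde F$, where, with $\hat v=e^{-it\omega}\tilde F$,
\begin{equation}\label{W}
W=2\iint e^{ix(\xi_1-\xi_2)}\chi_a(\xi_1-\xi_2)\big(1-\chi_b(\zeta-\xi)\big)m^\flat(\zeta,\xi)\hat v(\xi_1)\overline{\hat v(\xi_2)}\,d\xi_1d\xi_2.
\end{equation}
By \eqref{kernel}, these replacements change the symbol by $L^C(b^{1/4}+Tb^3+a/b)\le T^{-\delta}$ in Wiener norm. This is acceptable by Lemma \ref{res}.

The symbol $W$ is real by symmetry. For fixed $\xi$, the part $|\zeta|\sim\la'$ of the bilinear symbol in \eqref{W} has Wiener norm $\lesssim\jp\xi^3\jp{\la'}^2$. Each $\partial_x$ costs $a$ and each $\partial_\xi$ costs $b^{-1}$. Now \eqref{Wb} follows from \eqref{disp}.
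\end{proof}

\section{Interaction estimates}

\subsection{The potential}
Put $W_y(t,\xi)=W(t,y+t\omega'(\xi),\xi)$. By \eqref{Wb} and Lemma \ref{pot}, for an atom $F$ of size $e$ and center $y$,
\begin{equation}\label{Wy}
|W_y|'_\la+R|\partial_yW_y|_\la\lesssim\mu^2T^{-1-\delta/2},\qquad\cW F=W_yF+O_Z(\mu^2T^{-1-\delta/2}e).
\end{equation}

\begin{lemma}\label{prop}
If $\partial_tE=i\cW E+S$ on $[t_0,t]\subset[T_0,T^*]$, then $\|E(t)\|_Z\lesssim\|E(t_0)\|_Z+\int_{t_0}^t\|S\|_Z$. The constant does not depend on the number of dyadic intervals involved.
\end{lemma}

\begin{proof}
Let $M<\infty$ be the supremum of the norms of the propagators on $[t_0,t]$. If $F$ is an atom, then $e^{i\int W_y}F$ is an atom of comparable size, because $W_y$ is real and its variation is integrable. By \eqref{Wy}, it solves the homogeneous equation up to an error of total size $O(T_0^{-\delta/2}e)$. So $M\le C+CMT_0^{-\delta/2}$.
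\end{proof}

\subsection{Three atoms}
For atoms $F_j=g_je^{-iy_j\xi}$, the term $\cT_t(F_1,F_2,F_3)$ vanishes unless all three have frequencies comparable to some $\la\gtrsim L^{-1}$. Put $Y_j=(y_j-y_2)/\sqrt\kappa$, $\eta_*=-Y_1/\sqrt\kappa$, $\sigma_*=-Y_3/\sqrt\kappa$, and
\[
\cA=\chi_b(\eta)\chi_b(\sigma)g_1(\xi+\sigma)\bar g_2(\xi+\eta+\sigma)g_3(\xi+\eta).
\]
Completing the product in the phase gives the exact formula
\begin{equation}\label{three}
\cT_t(F_1,F_2,F_3)=\frac{ic}te^{iY_1Y_3}\tilde\cA\,e^{-i(y_1-y_2+y_3)\xi},\qquad\tilde\cA=\big(e^{-i\partial_\eta\partial_\sigma/\kappa}\cA\big)(\xi,\eta_*,\sigma_*).
\end{equation}

\begin{lemma}\label{triple}
If $\max|y_j-y_2|\ge T^{1/2+3\delta}$, then \eqref{three} is $O_Z(T^{-1-\delta}e_1e_2e_3)$. Otherwise $e^{iY_1Y_3}=O_2(1)$ and $\tilde\cA=O_2(\prod|g_j|_\la)$. In that case any factor $g$ of $\cA$ may be frozen at $(\eta_*,\sigma_*)$, and the error obeys the same bound with $|g|'_\la$ in place of $|g|_\la$.
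\end{lemma}

\begin{proof}
In the first case integrate by parts twice in $\sigma$ or $\eta$ in the definition of $\cT_t$. Each step gains $T^{-3\delta}L^C$, and the domain has area $O(T^{-1+4\delta})$. The same applies to two derivatives in $\xi$.

In the second case $R^{-1}\partial_\xi(Y_1Y_3)$, $\partial_\xi\eta_*$ and $\partial_\xi\sigma_*$ are $O(T^{-1/4})$. Center $(\eta,\sigma)$ at the stationary point and rescale by $\sqrt\kappa$. Four integrations by parts bound $\iint e^{-i\eta\sigma}\cA$ by $\sup_{|l|\le4}\jp{(\eta,\sigma)}^{-1}|\partial^l\cA|$. This gives both statements. Each $\xi$-derivative uses at most two more derivatives of $\cA$.
\end{proof}

The weights cause no loss here, because
\begin{equation}\label{weights}
\la^4w(\la)^{-2}\lesssim\jp\la^{-100}.
\end{equation}
In particular $\cT_t:Z^3\to Z$ has norm $O(T^{-1})$. Suppose that $F^{\rm app}$ is $O_Z(\mu)$ and solves \eqref{model}, with the same $\cW$, up to an error $O_Z(\rho/T)$. By Lemma \ref{prop} and Gronwall's inequality, on $[T,2T]$,
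\begin{equation}\label{stab}
\|F(t)-F^{\rm app}(t)\|_Z\lesssim\|F(T)-F^{\rm app}(T)\|_Z+\rho+\mu^2T^{-\beta}.
\end{equation}

\subsection{One dyadic interval}
Let $(F_n)$ be a list of atoms of total size $\lesssim\mu$. With $d_{nn'}=|y_n-y_{n'}|/R_{\la_n}$, define its \emph{interaction}
\[
Q=\sum_{\la_n\sim\la_{n'}\gtrsim L^{-1}}\Big(e_ne_{n'}\min(d_{nn'},d_{nn'}^{-1})+e_n'e_{n'}\mathbf 1_{d_{nn'}\le C}\Big)+\mu^2T^{-\beta}.
\]

\begin{prop}\label{step}
There is a real phase $\Theta(t,y,\xi)$, vanishing at $t=T$, with $|\Theta(t,y,\cdot)|'_\la\lesssim Q$ for all $y,\la$, such that the following holds. Let $F^\Theta=\sum e^{i\Theta(t,y_n,\xi)}F_n$. There is $F^c=O_Z(\mu Q)$ such that $F^\Theta+F^c$ solves \eqref{model} up to $O_Z(\mu Q/T)$.
\end{prop}

\begin{proof}
Set $\Theta=\int_T^t(W_y+U_y)$, where, with $\sigma=(\frac12(y_n+y_{n'})-y)/\kappa$,
\begin{equation}\label{U}
U_y(t,\xi)=\frac{c(\xi)}t\sum_{n,n'}\chi\Big(\frac{y_n-y_{n'}}{\sqrt\kappa}\Big)\big(2-\chi(\sqrt\kappa\,\sigma)\big)\chi_b(\sigma)\,(F_n\bar F_{n'})(\xi+\sigma).
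\end{equation}
This is real by symmetry in $n,n'$. A derivative $R^{-1}\partial_\xi$ on $F_n\bar F_{n'}$ produces $d_{nn'}$ or a variation. On any other factor it gains $T^{-\delta}$. By \eqref{weights},
\begin{equation}\label{Ub}
|U_y|'_\la\lesssim Q/T,\qquad U_y=O_2(\mu^2/T),\qquad R\,\partial_yU_y=O_2(\mu^2/T).
\end{equation}
With \eqref{Wy}, this gives the bound on $\Theta$. The rotated atoms have size $\lesssim e_n$ and variation $\lesssim e_n'+Qe_n$. The part $W_y$ of $\partial_t\Theta$ accounts for $i\cW F^\Theta$, by \eqref{Wy}.

Expand $\cT_t(F^\Theta,F^\Theta,F^\Theta)$ by \eqref{three}, applied to the rotated atoms, and drop the distant triples by Lemma \ref{triple}. Split each remaining term by
\[
1=(1-\chi(Y_1))(1-\chi(Y_3))+\tfrac12\chi(Y_1)(2-\chi(Y_3))+\tfrac12\chi(Y_3)(2-\chi(Y_1)).
\]

\emph{The oscillating part.} Since $t\partial_t(Y_1Y_3)=-Y_1Y_3$, we put
\[
F^c=-\sum c\,\frac{(1-\chi(Y_1))(1-\chi(Y_3))}{Y_1Y_3}\,e^{iY_1Y_3}\tilde\cA\,e^{-i(y_1-y_2+y_3)\xi}.
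\]
Differentiating $e^{iY_1Y_3}$ in time gives the first part of the splitting. On the other factors $t\partial_t$ costs at most $|Y_1|+|Y_3|+\jp\la^3$, the last term coming from $\partial_t\Theta$. Also $T\cW$ costs $\jp\la^3$. These powers of $\jp\la$ are absorbed by \eqref{weights}. On the support,
\[
\frac{1+|Y_1|+|Y_3|}{|Y_1Y_3|}\lesssim\min(d_{12},d_{12}^{-1})+\min(d_{32},d_{32}^{-1}).
\]
By Lemma \ref{atoms}(2), $F^c=O_Z(\mu Q)$, while $\cW F^c$ and the rest of $\partial_tF^c$ are $O_Z(\mu Q/T)$.

\emph{The resonant part.} The last two parts of the splitting have the same sum. So we treat the weight $\chi(Y_1)(2-\chi(Y_3))$. Freeze $\chi_b(\sigma)g_1\bar g_2$ by Lemma \ref{triple}. The remaining factors do not depend on $\sigma$, so $\tilde\cA$ becomes $\cA(\xi,\eta_*,\sigma_*)$. The cost is the variation of the first or second atom, or $T^{-\delta}$.

Next make three changes:
\begin{itemize}
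\item replace $\eta_*$ by $0$ in $\cA$, which turns \eqref{three} into $\frac{ic}t\chi_b(\sigma_*)(F_1\bar F_2)(\xi+\sigma_*)F_3(\xi)$;
\item replace $y_2$ by $\frac12(y_1+y_2)$ in $\sigma_*$ and $Y_3$;
\item remove the rotation $e^{i\Theta(y_1)-i\Theta(y_2)}$ from $F_1\bar F_2$.
\end{itemize}
Each has relative cost $O_2(d_{12})$, the last by \eqref{Wy} and \eqref{Ub}. The result is $\sum iU_{y_n}e^{i\Theta(y_n)}F_n$, and the errors sum to $O_Z(\mu Q/T)$. Finally, inserting $F^c$ into $\cT_t$ costs $O_Z(\mu Q/T)$.
\end{proof}

\section{Decay estimates for integrable data}

\subsection{Summation over time}
Let $T_j=2^jT_0$. Decompose $F(T_0)$ into atoms. Given a list with sum $F(T_j)$ and interaction $Q_j$, Proposition \ref{step} and \eqref{stab} give on $[T_j,T_{j+1}]$
\begin{equation}\label{err}
F=F^{\Theta_j}+O_Z(\mu Q_j+\mu^2T_j^{-\beta}).
\end{equation}
At time $T_{j+1}$ we keep the rotated atoms, decompose the error by Lemma \ref{atoms}(1), and add these \emph{new} atoms to the list. The center and the modulus of an atom never change.

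An atom enters $Q_j$ only if $\la\gtrsim T_j^{-\alpha}$. For those $j$ we have $R_\la(T_j)=T_j^{1/2}\la^{-3/4}$, and $R_\la(T_i)/R_\la(T_j)\lesssim2^{-(j-i)/4}$ for $i\le j$. Suppose that $\sum Q_i\le1$ over the steps made so far. Then an atom created with size $e$ and variation $e'$ keeps size $\lesssim e$. Summing over those $j$,
\begin{equation}\label{once}
\sum_je'(T_j)\lesssim e'+e\sum_iQ_i,\qquad\sum_j\min\big(d_{nn'}(T_j),d_{nn'}(T_j)^{-1}\big)\lesssim1.
\end{equation}
The second bound holds for every pair, wherever its centers lie.

\begin{proof}[Proof of Proposition \ref{main}(1)]
Here $T_0$ is absolute, and Lemma \ref{conseq} gives $\|F\|_Z\lesssim\ep$ on $[0,T_0]$. Let $\mathfrak m$ be the sum of the sizes at creation of all atoms made so far. By \eqref{once} and \eqref{err},
\[
\sum Q_j\lesssim\mathfrak m^2+\mu^2,\qquad\mathfrak m\lesssim\ep+\mu\sum Q_j+\mu^2.
\]
The first inequality bounds the interaction up to the current step, and the second then bounds $\mathfrak m$ after that step. Since $\mu=\ep^{2/3}$, induction gives $\mathfrak m\lesssim\ep$ and $\sum Q_j\lesssim\mu^2$. So $\|F\|_Z\lesssim\ep$ by \eqref{err}.
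\end{proof}

\subsection{Proof of Theorem \ref{thm1}(2)}
Let $\Phi(t,y,\xi)=\int_{T_0}^t(W_y+U_y)$. For fixed $\xi\ne0$, \eqref{Wy} and \eqref{Ub} give $\partial_y\partial_t\Phi=O(t^{-3/2})$. So $\Phi(t,y,\xi)-\Phi(t,0,\xi)$ converges for each $y$. Take $\Phi(t,\xi)=\Phi(t,0,\xi)$. By dominated convergence over the atoms, $e^{-i\Phi}F$ converges pointwise and in $L^2$ to some $F_\infty$. Also $\|u-v\|_{L^2}\to0$.

For each fixed pair in \eqref{U} with $y=0$, the product of the cutoffs is eventually $1$, and $R\sigma\to0$. Hence $tU_0\to-\pi^{-1}|\xi|^4|F_\infty|^2$.

It remains to show that $tW_0\to0$. By the bilinear bound behind \eqref{Wb}, it suffices to consider two fixed atoms. In \eqref{W} we may remove from the first one the frequencies within $b/4$ of $\xi$. By nonstationary phase, the remaining wave is $o(T^{-1/2})$ for $|x-t\omega'(\xi)|\le T^{1/2+3\delta/2}$. The kernel of \eqref{W} has mass $o(1)$ at larger distances. This completes the proof.\qed

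\section{Decay estimates for large packets}

\subsection{The Schr\"odinger time scale}
Let $A$ solve \eqref{nls} with Schwartz data $A_0$, and let $\mathsf a(s,k)=e^{isk^2}\hat A(s,k)$. Put
\[
F^a(t,\xi)=\frac1{\sqrt2}\,\chi\Big(\frac{\xi-1}{\ep^{1-\delta}}\Big)\,\mathsf a\Big(-\frac{\ep^2t}8,\frac{\xi-1}\ep\Big).
\]

\begin{lemma}\label{early}
Let $A_0$ be any Schwartz function and fix $s_1$. Assume \eqref{packet}, and \eqref{boot} with $\ep_1=\ep^{1/3}$. Then, for small $\ep$, $\|F-F^a\|_Z\le\ep^{\beta/5}$ for $t\le\min(T^*,s_1\ep^{-2})$.
\end{lemma}

\begin{proof}
Constants here depend on $A_0,s_1,\mu$. Up to a dyadic time comparable to $\ep^{-1/4}$, Lemma \ref{conseq} gives $\|F-F^a\|_Z\lesssim\ep^{1/4}$. After that let $E=\tilde F-F^a$, and note that $\ep^{1-\delta}\ll b$ and $\ep\sqrt T\lesssim1$.

The Fourier form of \eqref{nls} is $\partial_tF=\cT_t(F,F,F)$ without cutoffs and with $c,\kappa$ evaluated at $\xi=1$. Hence $\partial_tF^a-\cT_t(F^a,F^a,F^a)=O_Z(\ep^{5/2})$. Next, $\cW F^a$ is supported in $|\xi-1|\ll b$, where $F^a$ does not contribute to \eqref{W}. So $\|\cW F^a\|_Z\lesssim\|E\|_Z^2/T$.

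To bound the terms linear in $E$, let $E=ge^{-iy\xi}$ be an atom of size one. With $\zeta=\xi+\sigma$, the integral defining $\cT_t(F^a,F^a,E)$ is
\[
\iint F^a(\zeta)\bar F^a(\zeta+\eta)\,e^{-i\kappa\eta(\zeta-\xi)}\chi_b(\zeta-\xi)E(\xi+\eta)\,d\zeta\,d\eta.
\]
For fixed $\zeta,\eta$, the exponential is $e^{i\kappa(1)\eta\xi}O_2(1)$. So this term has $Z$ norm $\lesssim\|F^a\|_{L^1}^2\lesssim\ep^2$.

The integral defining $\cT_t(F^a,E,F^a)$ is $e^{iy(2-\xi)-i\kappa(\xi-1)^2}$ times
\[
\iint e^{i(k+k')(y+\kappa(\xi-1))-i\kappa kk'}\chi_b(k+1-\xi)\chi_b(k'+1-\xi)F^a(1+k)F^a(1+k')\,\bar g(2-\xi+k+k')\,dk\,dk'.
\]
The amplitude is a Schwartz function of $(k,k')/\ep$. So this is $O_2\big(\ep^2\jp{\ep(y+\kappa(\xi-1))}^{-2}\big)$. Cut it into $\xi$-intervals of length $T^{-1/2}$. On each, the factor in front is a linear exponential times $O_2(1)$. By Lemma \ref{atoms}(2), the total $Z$ norm is $\lesssim\ep^2/(\ep\sqrt T)$. Altogether,
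\[
\|\partial_tE-i\cW E\|_Z\lesssim\ep t^{-1/2}\|E\|_Z+t^{-1}\|E\|_Z^2+\ep^{5/2}+t^{-1-\beta}.
\]
At dyadic times $E$ jumps by $O_Z(T^{-\beta})$. Since $\int\ep t^{-1/2}dt\lesssim1$ on our interval, Lemma \ref{prop} and Gronwall's inequality give $\|E\|_Z\lesssim\ep^{\beta/4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Here $A=e^{is}\operatorname{sech}x$. Fix $s_1$. Since $\|F^a\|_Z\lesssim\|\mathsf a\|_{H^1}$, Lemma \ref{early} closes the bootstrap on $[0,s_1\ep^{-2}]$, with $\mu$ depending on $s_1$. At the final time it gives $\|u\|_{L^\infty}=(2^{-1/2}+o(1))\ep$. So $t^{1/2}\|u\|_{L^\infty}\ge\sqrt{s_1}/2$ for small $\ep$, and $s_1$ is arbitrary.
\end{proof}

\subsection{Proof of Proposition \ref{main}(2)}
We shall choose large dyadic numbers $K$ and $\Gamma$ and a small $\rho_0$, in this order. Constants $C$ depend only on $\mu$, constants $C_K$ also on $K$, and $C_*$ on $K$ and $\Gamma$.

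By Lemma \ref{ist}, $\|F^a\|_Z$ is bounded in terms of $A_0$ alone. Moreover, for $t\ge\ep^{-2}$, $F^a$ is an atom centered at $0$, with bounded size and with variation $O((\ep^2t)^{-1/4})$. Use Lemma \ref{early} with $s_1$ large. We find a dyadic time, which we rename $T_0$, at which $T_0^{-\beta}\le\rho_0$ and
\[
F(T_0)=g_0+O_Z(\rho_0),\qquad |g_0|_1\lesssim_{A_0}1,\qquad|g_0|_1'\le\rho_0.
\]

We run the scheme of Section 6 from $T_0$, counting the atoms of the $O_Z(\rho_0)$ term as new. The large atom becomes $g_0e^{i\Phi}$, where $\Phi=\int_{T_0}^t(W_0+U_0)$. It enters its own diagonal term in \eqref{U} only through $|g_0|^2$. So the bound on $\Theta_j$ holds with $Q_j^\flat$ in place of $Q_j$, where $Q_j^\flat$ is obtained by replacing $e_0'e_0$ with the variation of $|g_0|^2$. Let $\mathfrak q=\sum Q_j^\flat$, let $\mathfrak m$ be the total size of the new atoms, and put $\rho=\rho_0+\mathfrak m+\mathfrak q$. As in \eqref{once},
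\begin{equation}\label{big}
|\Phi|_1'\le C\mathfrak q,\qquad\sum_je_0'(T_j)+\sum_jQ_j\le C(\rho_0+\mathfrak q).
\end{equation}

We make one change to the scheme. Let $F_n$ be a new atom with $\la_n\sim1$ and size $e$, and let $T'$ be the first of its times $T_j$ at which $|y_n|\le K\sqrt{T_j}$. We remove it from the list at time $T'$, evolve it by the linearized equation, and return it to the list at time $\Gamma T'$.

\emph{The linearized passage.} Write $e^{-i\Phi(T')}F_n=\tilde\varphi\hat f+O_Z(e/K)$. Here $f$ is supported in $|y|\le4K\sqrt{T'}$, $\|\hat f\|_{L^\infty}\lesssim e$, and $\tilde\varphi$ is a cutoff to $|\xi|\sim1$. The remainder is included in the next error. For $T'\le t\le\Gamma T'$ put
\[
E=e^{i\Phi}\tilde\varphi\int\big(p(t,y,\xi)f(y)e^{-iy\xi}+\bar q(t,y,\xi)\bar f(y)e^{iy\xi}\big)\,dy,
\]
where $(p,q)=(1,0)$ at $t=T'$ and
\[
t\partial_t\begin{pmatrix}p\\q\end{pmatrix}=ic\begin{pmatrix}|g_0|^2&g_0^2e^{iy^2/\kappa}\\-\bar g_0^2e^{-iy^2/\kappa}&-|g_0|^2\end{pmatrix}\begin{pmatrix}p\\q\end{pmatrix}.
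\]
At $y=0$ the matrix is nilpotent and independent of $t$. In the variable $\ell=\log(t/T')$, the matrix differs from that value by $O(K^2e^{-\ell})$. Therefore $p$, $q$ and their derivatives in $y/\sqrt{T'}$ are bounded by $C_K(1+\ell)$. Their variation in $\xi$ is at most $C_*\rho$.

Expand $p,q$ in Fourier series in $y$, on an interval containing the support of $f$. This writes $E$ as a sum of translates of $\hat f$ and $\overline{\hat f}$, multiplied by factors of variation at most $C_*\rho$. So $E$ is a sum of boundedly many atoms centered at $0$, of size at most $C_*e$. By Bernstein's inequality, its variation at time $\Gamma T'$ is at most
\begin{equation}\label{exit}
\big(C_K\Gamma^{-1/2}\log\Gamma+C_*\rho\big)e\le\big(K^{-1}+C_*\rho\big)e,
\end{equation}
which fixes $\Gamma$.

Now freeze the factors of small variation by Lemma \ref{triple}. The term $\cT_t(g_0e^{i\Phi},g_0e^{i\Phi},E)$ becomes $\frac{ic}t|g_0|^2E$. The term $\cT_t(g_0e^{i\Phi},E,g_0e^{i\Phi})$ becomes $\frac{ic}tg_0^2e^{2i\Phi}\bar E$, with $e^{iy^2/\kappa}$ inserted in the $y$-integral. Also $U_0=\frac ct|g_0|^2+O_2(C_*\rho/t)$ and $F^\Theta=g_0e^{i\Phi}+O_Z(C_*\rho)$. With \eqref{Wy}, the equation for $(p,q)$ gives
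\[
\partial_tE=i\cW E+2\cT_t(F^\Theta,F^\Theta,E)+\cT_t(F^\Theta,E,F^\Theta)+O_Z(C_*\rho e/t).
\]
On each dyadic interval we apply \eqref{stab} to the sum of $F^\Theta+F^c$ and all the functions $E$ in passage. Each passage lasts $\log_2\Gamma$ steps. So the additional errors, including those quadratic in $E$, total at most $C\mathfrak m/K+C_*\rho^2$.

\emph{Summation.} By \eqref{once}, pairs of small atoms contribute at most $C_*\rho^2$ to $\mathfrak q$. A new atom with $\la_n\sim1$ is on the list only while $|y_n|>K\sqrt{T_j}$. So its pairs with the large atom contribute at most $Ce/K$. A returned atom has the same center as the large one, so only variations enter. By \eqref{once}, \eqref{big} and \eqref{exit}, these pairs contribute at most $(C/K+C_*\rho)e$. Using \eqref{err} and \eqref{big} for the errors, we obtain
\[
\mathfrak q\le C\rho_0+C\mathfrak m/K+C_*\rho^2,\qquad\mathfrak m\le C(\rho_0+\mathfrak q)+C\mathfrak m/K+C_*\rho^2.
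\]
Take $K\gg C^2$, then $\Gamma$ as in \eqref{exit}, then $\rho_0$ small. Induction over the steps, as in Section 6, gives $\rho\lesssim\rho_0$. Hence $F=g_0e^{i\Phi}+O_Z(C_*\rho_0)$ with $|\Phi|_1'\le1$. So $\|F\|_Z$ is bounded in terms of $A_0$ alone.\qed

\appendix

\section{Expansion of the equation}

\begin{proof}[Proof of Lemma \ref{expand}]
Let $\Psi(x,z)$, $z<0$, be the velocity potential at $(x,z+h(x))$, and let $\mathsf E=\left(\begin{smallmatrix}0&h_x\\h_x&-h_x^2\end{smallmatrix}\right)$. Then $\Delta\Psi=\operatorname{div}\mathsf F$ with $\mathsf F=\mathsf E\nabla\Psi$. Let $\Pi$ be the orthogonal projection onto gradients of functions vanishing at $z=0$. It commutes with $\partial_x$. Solving for $\nabla\Psi$, and testing the equation against harmonic functions, we get
\[
\mathsf F=\sum_{j\ge0}\mathsf E(\Pi\mathsf E)^j\nabla e^{z|D|}\phi,\qquad G(h)\phi=|D|\phi+\int_{-\infty}^0e^{z|D|}(\partial_x\mathsf F_1-|D|\mathsf F_2)\,dz.
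\]
Estimate $\mathsf F$ in $L^2_zW^{s,1}_x$, placing the outer $\mathsf E$ in $H^s$ and the other copies in $W^{s,\infty}$. For $2\le n\le6$ and $1\le s\le N-4$, the terms of total degree at least $n$ in $(h,\phi)$ satisfy
\[
\|P_\la(G(h)\phi)_{\ge n}\|_{L^1}\lesssim\la^{1/2}\jp\la^{-s}\|u\|_{H^{s+1}}^2\|u\|_{W^{s+1,\infty}}^{n-2}.
\]
The homogeneous terms are admissible by the recursion of \cite{CS1},
\[
G_n=\frac1{n!}|D|^{n-1}Dh^nD-\sum_{l=1}^n\frac1{l!}|D|^lh^lG_{n-l}.
\]
The nonlinearity in the second equation of \eqref{ww} is an analytic function of $h_x,\phi_x,G(h)\phi$. So $(\partial_t+i\Lambda)u$ has an admissible expansion with remainders of the same kind.

The quadratic terms in $(\partial_t+i\Lambda)v$ cancel, by $|D|=H\partial_x$ and Cotlar's identity $H(fg)=fHg+gHf+H(Hf\,Hg)$. Substituting an admissible polynomial for an input preserves admissibility. We may therefore express the terms of degree three, four and five through $v$, at the cost of an admissible polynomial in $u$ with degrees between six and ten.

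Finally, $\Lambda$ and $H\Lambda$ map $W^{s+1,p}$ to $W^{s,p}$ for all $1\le p\le\infty$. In each monomial place two inputs in $L^2$-based spaces and the others in $L^\infty$-based spaces. Taking $s=90$ above gives \eqref{rem}, and taking $s=N-4$ gives \eqref{crude}.
\end{proof}

\section{Soliton-free solutions of the Schr\"odinger equation}

We use the following facts from inverse scattering \cite{ZS,FT}. Schwartz solutions of \eqref{nls} have uniformly bounded Sobolev norms. If $A_0$ is soliton-free, there is a Schwartz solution $p$ of $ip_s+p_{xx}=0$ such that the Gelfand--Levitan--Marchenko formula holds at each time:
\begin{equation}\label{glm}
A(x)=p(x)-\int_0^\infty p(x+z)\big(\mathsf P_x^*(I+\mathsf P_x\mathsf P_x^*)^{-1}p(x+\cdot)\big)(z)\,dz.
\end{equation}
Here $\mathsf P_x$ is the Hankel operator on $L^2(0,\infty)$ with kernel $p(x+z+z')$.

\begin{lemma}\label{ist}
If $A_0$ is soliton-free, then $\sup_s\|\mathsf a(s)\|_{L^\infty}<\infty$, and $\|\mathsf a(s)\|_{H^j}\lesssim_{j,\theta}\jp s^\theta$ for all $j$ and all $\theta>0$.
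\end{lemma}

\begin{proof}
Let $J=x+2is\partial_x$, so that $\|J^jA\|_{L^2}\sim\|\partial_k^j\mathsf a\|_{L^2}$. The map $p\mapsto A$ in \eqref{glm} commutes with translations, modulations and constant phases, and hence with $e^{i\nu J}$. Differentiate $j$ times at $\nu=0$. We have $\|\mathsf P_x\|\le\|\hat p\|_{L^\infty}$ and $\|(I+\mathsf P_x\mathsf P_x^*)^{-1}\|\le1$. The norms of $J^lp$ in $L^2$, $L^\infty$ and $\mathcal FL^\infty$ are bounded in $s$. It follows that $\|J^jA\|_{L^\infty}\lesssim_j1$.

The local conservation of mass and the Sobolev bounds give $\|\jp x^jA\|_{L^2}\lesssim\jp s^j$ for every $j$. By interpolation, $\|\jp x^jJ^jA\|_{L^2}\lesssim\jp s^{2j}$. Splitting at $|x|=\jp s^2$, we get $\|\mathsf a\|_{H^j}\lesssim_j\jp s$ for every $j$. Interpolation with the conserved $L^2$ norm gives the second claim.

For $|s|\ge1$, stationary phase as in \eqref{three} gives $\partial_s\mathsf a=ic_1|s|^{-1}|\mathsf a|^2\mathsf a+O(s^{-2}\|\mathsf a\|_{H^{10}}^3)$ with $c_1$ real. This gives the first claim.
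\end{proof}

\begin{thebibliography}{99}
\bibitem{AIT} A. Ai, M. Ifrim, D. Tataru, \emph{Two dimensional gravity waves at low regularity II: global solutions}, Ann. Inst. H. Poincar\'e C 39 (2022).
\bibitem{ABZ} T. Alazard, N. Burq, C. Zuily, \emph{On the Cauchy problem for gravity water waves}, Invent. Math. 198 (2014).
\bibitem{AD} T. Alazard, J.-M. Delort, \emph{Global solutions and asymptotic behavior for two dimensional gravity water waves}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015); \emph{Sobolev estimates for two dimensional gravity water waves}, Ast\'erisque 374 (2015).
\bibitem{CS1} W. Craig, C. Sulem, \emph{Numerical simulation of gravity waves}, J. Comput. Phys. 108 (1993).
\bibitem{CS2} W. Craig, C. Sulem, \emph{Mapping properties of normal forms transformations for water waves}, Boll. Unione Mat. Ital. 9 (2016).
\bibitem{DIP1} Y. Deng, A. Ionescu, F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, I: deterministic energy estimates}, Comm. Pure Appl. Math. 78 (2025); arXiv:2211.10826.
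\bibitem{DIP2} Y. Deng, A. Ionescu, F. Pusateri, \emph{On the wave turbulence theory of 2D gravity waves, II: propagation of randomness}, arXiv:2504.14304.
\bibitem{DZ} A. Dyachenko, V. Zakharov, \emph{Is free-surface hydrodynamics an integrable system?}, Phys. Lett. A 190 (1994).
\bibitem{FT} L. Faddeev, L. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.
\bibitem{Gl} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).
\bibitem{HN} N. Hayashi, P. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. 120 (1998).
\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, \emph{Rough global solutions for 3D gravity waves with nonlocalized data}, arXiv:2611.36584.
\bibitem{IT} M. Ifrim, D. Tataru, \emph{Two dimensional water waves in holomorphic coordinates II: global solutions}, Bull. Soc. Math. France 144 (2016).
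\bibitem{IT2} M. Ifrim, D. Tataru, \emph{Long time solutions for 1D cubic dispersive equations, Part II: the focusing case}, arXiv:2210.17007.
\bibitem{IP} A. Ionescu, F. Pusateri, \emph{Global solutions for the gravity water waves system in 2d}, Invent. Math. 199 (2015).
\bibitem{KP} J. Kato, F. Pusateri, \emph{A new proof of long-range scattering for critical nonlinear Schr\"odinger equations}, Differential Integral Equations 24 (2011).
\bibitem{KS} M. Klaus, J. K. Shaw, \emph{On the eigenvalues of Zakharov--Shabat systems}, SIAM J. Math. Anal. 34 (2003).
\bibitem{Sj} J. Sj\"ostrand, \emph{An algebra of pseudodifferential operators}, Math. Res. Lett. 1 (1994).
\bibitem{SW} Q. Su, S. Wang, \emph{A new structure for the 2D water wave equation: energy stability and global well-posedness}, arXiv preprint, March 2025.
\bibitem{TW} N. Totz, S. Wu, \emph{A rigorous justification of the modulation approximation to the 2D full water wave problem}, Comm. Math. Phys. 310 (2012).
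\bibitem{Wu97} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 2-D}, Invent. Math. 130 (1997).
\bibitem{Wu09} S. Wu, \emph{Almost global wellposedness of the 2-D full water wave problem}, Invent. Math. 177 (2009).
\bibitem{Wu20} S. Wu, \emph{The quartic integrability and long time existence of steep water waves in 2D}, arXiv:2010.09117.
\bibitem{ZS} V. Zakharov, A. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972).
\end{thebibliography}

\end{document}
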